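\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Sel}{\mathrm{Sel}}
\newcommand{\ord}{\mathrm{ord}}

\begin{document}
\title[Non-vanishing of $p$-adic heights]{Non-vanishing of $p$-adic heights in every quadratic twist family of elliptic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every elliptic curve over $\Q$ has, at every good ordinary prime $p$, infinitely many quadratic twists of rank one that satisfy Schneider's conjecture on the non-degeneracy of the $p$-adic height. There are $\gg X/(\log X)^{2/5}$ such twists up to $X$. For odd $p$, their $p$-adic $L$-functions have a simple zero at the centre. The proof compares a transcendence bound for points of $p$-adic height zero with a supply of twists having small generators.
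\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This article concerns the cyclotomic $p$-adic height on the quadratic twists of a fixed elliptic curve
$$E: y^2=x^3+Ax+B,\qquad A,B\in\Z .$$
Let $N$ be the conductor of $E$ and put $\Delta=-16(4A^3+27B^2)$. For a square-free integer $d$, the twist $E^d$ is given by $dy^2=x^3+Ax+B$. We regard $E^d(\Q)$ as a subgroup of $E(\Q(\sqrt d))$, so its non-zero points have rational $x$-coordinate. The N\'eron--Tate height is denoted by $\hat h$, and the letter $q$ always denotes a prime.

\subsection{Schneider's conjecture}
At a good ordinary prime there is a canonical $p$-adic analogue of $\hat h$, due to Schneider \cite{Sch1} and Mazur--Tate \cite{MT83}.

\begin{conj}[Schneider]\label{conj}
The canonical cyclotomic $p$-adic height pairing of an elliptic curve over $\Q$ at a good ordinary prime is non-degenerate on the Mordell--Weil group modulo torsion.
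\end{conj}

In rank one, the conjecture says that a generator has non-zero height. Bertrand proved this for curves with complex multiplication \cite{Ber}, and Burungale--Disegni obtained generic non-vanishing for CM abelian varieties in anticyclotomic families \cite{BD}. The rank one analogue at supersingular primes is also known \cite{Kob}. For ordinary curves without complex multiplication, the conjecture can be checked numerically in examples \cite{MST}, and the variation of the height of a section in an algebraic family was studied by Wuthrich \cite{Wut}.

The natural next question is whether a \emph{given} curve has infinitely many rank one twists satisfying the conjecture at a \emph{given} prime. Parametric families of points do not answer it, because the ranks of the resulting twists are not under control. Our main result answers it for all curves and all good ordinary primes. Here is a simplified form.

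\begin{thm}[Theorem \ref{thm:main}]\label{thm:simple}
Let $E/\Q$ be an elliptic curve and $p$ a prime of good ordinary reduction. For large $X$ there are
$$\gg_{E,p}\ \frac{X}{(\log X)^{2/5}}$$
square-free integers $d$ with $|d|\le X$ and $p\nmid d$ such that
\begin{enumerate}
\item $\operatorname{rank}E^d(\Q)=\ord_{s=1}L(E^d,s)=1$, and
\item Conjecture \ref{conj} holds for $E^d$ at $p$.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor:simple}
Suppose also that $p$ is odd. For each of these $d$, the $p$-adic $L$-function $L_p(E^d,s)$ has a simple zero at $s=1$. The characteristic series of the dual $p^\infty$-Selmer group of $E^d$ over the cyclotomic $\Z_p$-extension has a simple zero at the trivial character.
\end{cor}

\subsection{Isotropic points and small generators}
We call a non-torsion point \textbf{isotropic} if its $p$-adic height vanishes. The first ingredient is a bound for the number of such points.

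\begin{thm}[Theorem \ref{thm:count}]\label{thm:count-simple}
For $T\ge1$, only $O(T^2)$ twists $E^d$ have an isotropic rational point $P$ with $\hat h(P)\le T$.
\end{thm}

It therefore suffices to find many more than $T^2$ twists of rank one whose generators have height at most $T$. For $d$ of size $X$, the Birch and Swinnerton-Dyer formula bounds this height by a constant times
$$X^{1/2}\,L'(E^d,1)/\mathrm{Tam}(d),$$
where $\mathrm{Tam}(d)$ is the product of the Tamagawa numbers at the primes dividing $d$. There are about $X$ twists, so the comparison is decided by powers of $\log X$.

For most $d$ with root number $-1$ one has $L'(E^d,1)\le(\log X)^{1/2+o(1)}$ and $\mathrm{Tam}(d)=(\log X)^{\kappa+o(1)}$, where
\begin{equation}\label{eq:kappa}
\kappa=2\log 2,\quad \tfrac32\log2,\quad \tfrac23\log 2,\quad \tfrac56\log2
\qquad\text{for}\qquad [\Q(E[2]):\Q]=1,\ 2,\ 3,\ 6 .
\end{equation}
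When $\kappa>1/2$, typical twists are enough. The difficult case is that of a cyclic cubic $2$-division field, where $\kappa=0.462\ldots$ and Theorem \ref{thm:count-simple} says nothing about typical twists. In that case we use integers $d$ with unusually many prime factors that split in $\Q(E[2])$. These integers have density zero, so density one theorems on ranks do not apply to them. We control their ranks by a $2$-descent, which costs a factor $2$ in the count for each split prime. Each such prime reduces $T^2$ by a factor $16$, and this is enough.

\subsection{Further remarks}

\begin{rem}
Two of our inputs are recent preprints: Smith's theorem on Selmer coranks \cite{Smi}, and the Birch and Swinnerton-Dyer formula in Selmer corank at most one \cite{OAI}. We use them as stated in \S\ref{subsec:bsd}. Sections \ref{sec:count}--\ref{sec:selmer} use neither of them, except to quote the inequality $L'(E^d,1)\geq0$, which also follows from the Gross--Zagier formula.
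\end{rem}

\begin{rem}
We do not prove Conjecture \ref{conj} for any prescribed twist. When $\Q(E[2])$ is cubic, we also do not obtain a positive proportion of twists.
\end{rem}

\begin{rem}
The auxiliary polynomial in \S\ref{sec:count} comes from Th.~Schneider's method, as used to count rational points on transcendental curves by Bombieri--Pila \cite{BP} and Masser \cite{Mas}. The mollifier in \S\ref{sec:moment} and the exponents (\ref{eq:kappa}) are taken from the work of Radziwi\l\l--Soundararajan on twists of even sign \cite{RS}. The first moment computation follows their paper and Iwaniec \cite{Iwa}. The method of changing one local condition at a time in \S\ref{sec:selmer} is that of Mazur--Rubin \cite{MR} and Klagsbrun--Mazur--Rubin \cite{KMR}.
\end{rem}

\subsection{Structure of this article}
In \S\ref{sec:review} we fix conventions on heights and state the results we quote. Sections \ref{sec:count}, \ref{sec:moment} and \ref{sec:selmer} are independent of each other. They contain the count of isotropic points, the bound for central derivatives and the $2$-descent. We combine them in \S\ref{sec:main} and deduce Corollary \ref{cor:simple} in \S\ref{sec:app}.

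\section{Review of heights and ranks}\label{sec:review}

\subsection{$p$-adic heights}
Write $x=\wp(z)$ and $y=\wp'(z)/2$, and let $\sigma(z)=z+\cdots\in\Q[[z]]$ be the Weierstrass sigma function. Let $p$ be any prime and $c\in\Q_p$. Put
$$\sigma_c(z)=\sigma(z)\exp(-cz^2/2),\qquad u=1/\wp(z)=z^2+\cdots .$$
The even series $\wp\sigma_c^2$ can be written as
$$\wp(z)\sigma_c(z)^2=G(u),\qquad G\in1+u\,\Q_p[[u]],$$
and $G$ has positive radius of convergence. Fix $e\ge1$ such that $G(p^et)\in1+pt\,\Z_p\langle t\rangle$. Here $\Z_p\langle t\rangle$ is the ring of power series over $\Z_p$ whose coefficients tend to zero.

We call a non-torsion point $P\in E^d(\Q)$ \textbf{admissible} if $\ord_p\,x(P)<-e$ and $\ord_q\,x(P)<0$ for all $q\mid\Delta$. These conditions define open subgroups of the local points of $E$, so non-zero multiples of admissible points are admissible. Each $\Q_q$ has only finitely many quadratic extensions. Hence there is an integer $n_0\ge1$, \emph{independent of $d$}, such that $n_0P$ is admissible for every non-torsion $P\in E^d(\Q)$.

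\begin{prop}[Bernardi, Mazur--Tate]\label{prop:height}
There is a quadratic form $h_{p,c}:E^d(\Q)\to\Q_p$ such that
\begin{equation}\label{eq:height}
h_{p,c}(P)=\log_p\frac{\sigma_c(z(P))^2}{b}=\log_p\frac{G(b/a)}{a}
\end{equation}
whenever $P$ is admissible and $x(P)=a/b$ in lowest terms. If $E$ has good ordinary reduction at $p$, there is a value of $c$, independent of $d$, for which $h_{p,c}$ is a non-zero constant multiple of the canonical $p$-adic height.
\end{prop}
\begin{proof}
See \cite{Brn}, \cite{MT91} and \cite[\S\S1--2]{MST}, applied to $E$ over $\Q(\sqrt d)$. The value of $c$ is the one for which $\sigma_c$ is the Mazur--Tate sigma function of $E/\Q_p$.
\end{proof}

From now on, ``isotropic'' refers to $h_{p,c}$ for an arbitrary fixed pair $(p,c)$.

\subsection{Ranks and the Birch and Swinnerton-Dyer formula}\label{subsec:bsd}

\begin{thm}[Smith]\label{thm:smith}
For every elliptic curve $E/\Q$, only $o(X)$ square-free integers $d$ with $|d|\le X$ satisfy $\operatorname{corank}_{\Z_2}\Sel_{2^\infty}(E^d/\Q)\ge2$.
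\end{thm}
\begin{proof}
See \cite[Thm. 1.1]{Smi}.
\end{proof}

\begin{thm}[OpenAI]\label{thm:bsd}
Let $E'/\Q$ be an elliptic curve whose $2^\infty$-Selmer group has corank at most one. Then its analytic rank and its Mordell--Weil rank equal this corank, its Tate--Shafarevich group is finite, and the Birch and Swinnerton-Dyer leading term formula holds.
\end{thm}
\begin{proof}
See \cite{OAI}.
\end{proof}

\subsection{The family of twists}\label{subsec:family}
In this subsection and in \S\S\ref{sec:moment}--\ref{sec:selmer}, we assume that $E$ has root number $-1$. Fix a positive multiple $M$ of $8\Delta$. If $\Q(E[2])$ is cubic, we also require its conductor to divide $M$. Put
$$\D=\{d>0: d \text{ square-free},\ d\equiv1\bmod M\}.$$
Let $\chi_d=\left(\frac d\cdot\right)$ be the Kronecker symbol. For $d\in\D$, the curve $E^d$ has conductor $Nd^2$ and root number $-1$, and its real period is that of $E$ divided by $\sqrt d$. At $q\mid d$ it has reduction type $I_0^*$ with Tamagawa number $\#E(\F_q)[2]$. Thus
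$$\mathrm{Tam}(d)=\prod_{q\mid d}\#E(\F_q)[2].$$

\begin{cor}\label{cor:generator}
Let $d\in\D$. Then $L'(E^d,1)\ge0$. If $\Sel_{2^\infty}(E^d/\Q)$ has corank at most one, then $E^d$ has analytic and Mordell--Weil rank one, and a generator $P_d$ of $E^d(\Q)$ modulo torsion satisfies
$$\hat h(P_d)\ll_E \sqrt d\;L'(E^d,1)/\mathrm{Tam}(d).$$
\end{cor}
\begin{proof}
The second assertion follows from Theorem \ref{thm:bsd}, since the root number is $-1$ and the torsion has order at most $16$. If $L'(E^d,1)\ne0$, then the corank is one by Gross--Zagier and Kolyvagin, and the leading term formula shows that $L'(E^d,1)>0$.
\end{proof}

\section{Counting isotropic points}\label{sec:count}

In this section, implied constants depend only on $E$, $p$ and $c$.

\begin{thm}\label{thm:count}
For $T\ge1$, there are $O(T^2)$ square-free integers $d$ such that $E^d(\Q)$ contains a non-torsion point $P$ with $h_{p,c}(P)=0$ and $\hat h(P)\le T$.
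\end{thm}

\subsection{A transcendental curve}
Put $w=2(p-1)$ and $F(t)=G(p^et)^w\in\Z_p\langle t\rangle$. Let $P$ be admissible and isotropic, with $x(P)=a/b$ in lowest terms. Write
$$H(P)=\log\max(|a|,|b|),\qquad t_P=\frac{b/p^e}{a}\in p\Z_p .$$
Both $a$ and $G(b/a)$ are $p$-adic units. By (\ref{eq:height}) their quotient is a root of unity in $\Q_p$. Therefore
$$Q_P:=(t_P,F(t_P))=\Big(\frac{b/p^e}{a},\,a^w\Big)$$
is a rational point on the graph of $F$.

\begin{lem}\label{lem:trans}
If $R\in\Q[t,Y]$ is non-zero, then $R(t,F(t))\ne0$.
\end{lem}
\begin{proof}
Otherwise $\sigma_c^{2w}$ satisfies a non-trivial polynomial equation over $\Q(\wp)$. This is an identity of Laurent series over $\Q(c)$. After embedding $\Q(c)$ in $\mathbb C$, it becomes an identity of meromorphic functions. Every translate of $\sigma_c^{2w}$ by a period of $\wp$ satisfies the same equation, so there are only finitely many such translates. Hence the entire function $\sigma_c^{2w}$ is periodic under a lattice. It is then constant, which is absurd.
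\end{proof}

Let $U(u)=1-2Au^2-8Bu^3+A^2u^4$. The duplication formula for $\wp$ and the identity $\sigma_c(2z)=-\wp'(z)\sigma_c(z)^4$ give
$$u(2z)=\frac{4u(1+Au^2+Bu^3)}{U(u)},\qquad G(u(2z))=U(u)\,G(u)^4 .$$
Consequently $Q_{2P}=\varphi(Q_P)$, where
\begin{equation}\label{eq:dup}
\varphi(t,Y)=\Big(\frac{4t(1+Au^2+Bu^3)}{U(u)},\ U(u)^wY^4\Big),\qquad u=p^et .
\end{equation}
Note that $U(p^et_P)$ is a $p$-adic unit.

For $R\in\Z[t,Y]$, let $\|R\|$ be the sum of the absolute values of its coefficients.

\begin{lem}\label{lem:extra}
Let $R\in\Z[t,Y]$ be non-zero of total degree at most $D$, and suppose that it vanishes at $k$ distinct points $Q_P$. Then $R(Q_{P'})=0$ for every admissible isotropic point $P'$, on any twist, such that
$$\log\|R\|+(w+1)DH(P')<k\log p .$$
\end{lem}
\begin{proof}
The series $R(t,F(t))\in\Z_p\langle t\rangle$ has $k$ distinct zeros $t_i\in p\Z_p$, so it is divisible in that ring by $\prod(t-t_i)$. Hence $R(Q_{P'})\in p^k\Z_p$. If $a$ is the numerator of $x(P')$, then $a^DR(Q_{P'})$ is an integer divisible by $p^k$. Its absolute value is at most $\|R\|\exp((w+1)DH(P'))<p^k$, so it is zero.
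\end{proof}

\subsection{Proof of Theorem \ref{thm:count}}
The $x$-coordinate of a non-torsion point of $E^d(\Q)$ determines $d$, and $H(n_0P)\ll\hat h(P)+1$. So it suffices to prove $\#\Sigma\ll T^2$, where $\Sigma$ is the set of all $Q_P$ with $P$ admissible and isotropic on some twist and $H(P)\le T$.

\subsubsection{Step 1: an algebraic curve through $\Sigma$}
Let $D$ be the least even integer greater than $12(w+3)T$, and put $k=D^2/4$. We may assume $\#\Sigma\ge k$. Choose $k$ points of $\Sigma$.

The number $n$ of monomials of total degree at most $D$ satisfies $2k\le n\le(D+1)^2$. Vanishing at a point of $\Sigma$ is a linear condition with integer coefficients bounded by $\exp((w+1)DT)$. Siegel's lemma gives a non-zero $R\in\Z[t,Y]$ of degree at most $D$ which vanishes at the chosen points and satisfies
$$\log\|R\|\le2\log n+(w+1)DT\le(w+5)DT .$$
Since $(2w+6)DT<k\log p$, Lemma \ref{lem:extra} shows that $R$ vanishes on all of $\Sigma$.

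\subsubsection{Step 2: the irreducible components}
Let $R_i$ be the non-constant irreducible factors of $R$ in $\Z[t,Y]$, with degrees $D_i$. Let $k_i$ be the number of points of $\Sigma$ at which $R_i$ vanishes. The Mahler measure $\mathrm M$ is multiplicative, is at least $1$ on non-zero integral polynomials, and satisfies $\|R_i\|\le4^{D_i}\mathrm M(R_i)$ and $\mathrm M(R)\le\|R\|$. Hence
\begin{equation}\label{eq:factors}
\sum_i D_i\le D,\qquad \sum_i\log\|R_i\|\ll DT .
\end{equation}

Fix a constant $C$ such that $H(2P)\le CT$ whenever $Q_P\in\Sigma$. Suppose that
$$k_i\log p>\log\|R_i\|+(w+1)CD_iT .$$
By Lemma \ref{lem:extra}, $R_i(Q_{2P})=0$ for all $Q_P\in\Sigma$. Thus the $k_i$ points are common zeros of $R_i$ and
$$R_i^*=U(p^et)^{D_i}\cdot(R_i\circ\varphi).$$
By (\ref{eq:dup}), $R_i^*$ is a polynomial of degree $O(D_i)$.

Assume that $R_i$ divides $R_i^*$, and let $Q_P$ be one of the $k_i$ points. Induction gives $R_i(Q_{2^jP})=0$ for all $j\ge0$. As $P$ has infinite order, $R_i(t,F(t))$ has infinitely many zeros in $\Z_p$. It is then zero by Strassmann's theorem, contrary to Lemma \ref{lem:trans}. So $R_i$ and $R_i^*$ are coprime, and B\'ezout's theorem gives $k_i\ll D_i^2$.

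In all cases, therefore, $k_i\ll\log\|R_i\|+D_iT+D_i^2$. Summing over $i$ and using (\ref{eq:factors}), we obtain $\#\Sigma\ll DT+D^2\ll T^2$. \qed

\section{Central derivatives in sifted families}\label{sec:moment}

We keep the notation of \S\ref{subsec:family}. Implied constants may depend on $E$, $M$ and $\varepsilon$. Write $L(E,s)=\sum\lambda(n)n^{1/2-s}$. We use the bounds $|\lambda(q)|\le2$ and $\lambda(n)\ll n^\varepsilon$, the relation $\lambda(q^2)=\lambda(q)^2-1$ for $q\nmid M$, and the Rankin--Selberg estimate
\begin{equation}\label{eq:RS}
\sum_{q\le Z}\frac{\lambda(q)^2}{q}=\log\log Z+O(1).
\end{equation}
Fix a smooth function $\Phi\ge0$ supported in $[1/2,3]$, with $\Phi\ge1$ on $[1,2]$. Put $\widetilde\Phi(s)=\int\Phi(t)t^s\,dt$.

\subsection{The probabilistic model}
Let $\widehat\D$ be the set of $\delta\in\widehat\Z$ with $\delta\equiv1\bmod M$ and $q^2\nmid\delta$ for all $q$. Let $\mathfrak d>0$ be its Haar measure, and let $\EE$ denote the mean over $\widehat\D$. The components of $\delta$ at different primes are independent. For $q\mid M$ we have $\chi_\delta(q)=1$. For $q\nmid M$, the symbol $\chi_\delta(q)$ is zero with probability $1/(q+1)$, and the values $\pm1$ are equally likely. Put
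$$L_q(s)=\sum_{j\ge0}\lambda(q^j)\chi_\delta(q)^jq^{-j(1/2+s)} .$$
For $q\nmid M$ we have
$$\EE[L_q(s)]=1+\frac q{q+1}\sum_{j\ge1}\frac{\lambda(q^{2j})}{q^{j(1+2s)}} .$$
For $\operatorname{Re}s\ge-1/8$, this is $1+O(q^{-3/2})$ times the Euler factor at $q$ of the entire function $L(1+2s,\mathrm{Sym}^2E)$, taken in its unitary normalization.

For a function $\varrho$ on $\Z$ of period $Q$, define
\begin{equation}\label{eq:model}
\mathcal M(s,\varrho)=\sum_{n\ge1}\frac{\lambda(n)\,\EE[\varrho(\delta)\chi_\delta(n)]}{n^{1/2+s}}
=\EE\Big[\varrho\prod_{q\in\mathcal P}L_q(s)\Big]\prod_{q\notin\mathcal P}\EE[L_q(s)] .
\end{equation}
Here $\mathcal P$ is any finite set of primes containing those dividing $QM$. This function continues holomorphically to $\operatorname{Re}s\ge-1/8$. If $|\varrho|\le1$, it is $\ll Q^\varepsilon(1+|s|)^{O(1)}$ there.

\subsection{The first moment with periodic weights}

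\begin{lem}\label{lem:moment}
There are constants $\eta,C>0$ such that, for all $\varrho$ of period $Q$ with $|\varrho|\le1$ and all large $X$,
\begin{align}
\sum_{d\in\D}\varrho(d)\Phi\Big(\frac dX\Big)&=\mathfrak dX\widetilde\Phi(0)\,\EE[\varrho]+O(QX^{1/2}),\label{eq:zeroth}\\
\sum_{d\in\D}\varrho(d)L'(E^d,1)\Phi\Big(\frac dX\Big)&=\frac{\mathfrak dX}{\pi i}\oint K(s)\,\mathcal M(s,\varrho)\frac{ds}{s^2}+O(Q^CX^{1-\eta}).\label{eq:first}
\end{align}
The integral is over the circle $|s|=1/\log X$, and $K(s)=\widetilde\Phi(s)\Gamma(1+s)(\sqrt NX/2\pi)^s$.
\end{lem}

\begin{proof}
We may assume $M\mid Q$. For (\ref{eq:zeroth}), insert $\mu^2(d)=\sum_{\alpha^2\mid d}\mu(\alpha)$. Each $\alpha\le\sqrt{3X}$ contributes an error $O(Q)$, and completing the sum over $\alpha$ costs $O(X^{1/2})$.

We turn to (\ref{eq:first}), allowing $\varepsilon$ to change from line to line. For every positive $d\equiv1\bmod M$, put
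$$\mathcal L(d)=2\sum_{n\ge1}\frac{\lambda(n)\chi_d(n)}{\sqrt n}W\Big(\frac nd\Big),\qquad
W(y)=\frac1{2\pi i}\int_{(1)}\Gamma(1+s)\Big(\frac{\sqrt N}{2\pi y}\Big)^s\frac{ds}{s^2}.$$
The functional equation gives $\mathcal L(d)=L'(E^d,1)$ for $d\in\D$. We may assume $Q\le X$, since otherwise the claim is trivial for large $C$. Insert the formula for $\mu^2(d)$ again, and let $Y$ be a small power of $X$.

\emph{Step 1: the terms $\alpha>Y$.} Here $d=f^2d_1$ with $d_1$ square-free and $f>Y$, and each $d$ arises from $O(X^\varepsilon)$ values of $\alpha$. The Dirichlet series defining $\mathcal L(d)$ is $L(E^{d_1},1+s)$ with the Euler factors at $f$ removed. Heath-Brown's quadratic large sieve \cite{HB} and the approximate functional equation give the standard bound
$$\sum_{d_1\le X_1}|L(E^{d_1},1+\varepsilon+it)|\ll\big(X_1(1+|t|)\big)^{1+\varepsilon}.$$
Moving the contour to $\operatorname{Re}s=\varepsilon$ and summing over $f>Y$, we find that these terms contribute $O(X^{1+\varepsilon}/Y)$.

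\emph{Step 2: Poisson summation.} Fix $\alpha\le Y$. Let $\varrho_\alpha$ be $\varrho$ times the indicator function of the conditions $d\equiv1\bmod M$ and $\alpha^2\mid d$. It has period $Q_\alpha=Q\alpha^2$. Put $F_n(y)=2\Phi(y/X)W(n/y)$. For every fixed $j$, its Fourier transform satisfies
\begin{equation}\label{eq:decay}
\widehat F_n(\xi)\ll_j X^{1+\varepsilon}(1+X|\xi|)^{-j}(1+n/X)^{-j},
\end{equation}
and the same bound holds after applying $n\partial_n$ or $\xi\partial_\xi$. In particular, the terms with $n>X^{1+\varepsilon}$ are negligible.

Write $n=n_1n_2$, where $n_2$ is the product of the primes $q\nmid Q_\alpha$ dividing $n$ exactly once. Then $n_1$ is square-full away from $Q_\alpha$, so
\begin{equation}\label{eq:full}
\sum_{n_1}n_1^{-1/2-\varepsilon}\ll Q_\alpha^\varepsilon .
\end{equation}
The function $\varrho_\alpha(d)\chi_d(n_1)$ has period
$$Q'=Q_\alpha\prod_{q\mid n_1,\ q\nmid Q_\alpha}q\ \le\ Q_\alpha\sqrt{n_1},$$
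which is prime to $n_2$. Poisson summation modulo $Q'n_2$ gives
\begin{equation}\label{eq:poisson}
\sum_d\varrho_\alpha(d)\chi_d(n)F_n(d)=\frac{\iota(n_2)}{\sqrt{n_2}}\sum_{\nu\in\Z}\Big(\frac{\nu Q'}{n_2}\Big)\beta(\nu\overline{n_2})\,\widehat F_n\Big(\frac\nu{Q'n_2}\Big).
\end{equation}
Here $\iota(n_2)$ is $1$ or $i$ according as $n_2\equiv1$ or $3\bmod 4$, the bar denotes inversion modulo $Q'$, and
$$\beta(v)=\frac1{Q'}\sum_{b\bmod Q'}\varrho_\alpha(b)\chi_b(n_1)\exp(2\pi ibv/Q'),\qquad|\beta(v)|\le1 .$$

\emph{Step 3: the frequencies $\nu\ne0$.} By (\ref{eq:decay}), their contribution to (\ref{eq:poisson}) is $O(X^\varepsilon Q'\sqrt{n_2})$. After multiplication by $\lambda(n)/\sqrt n$ this becomes $O(X^\varepsilon Q_\alpha)$. By (\ref{eq:full}), only $O(X^{1+\varepsilon}Y^{-5})$ of the relevant $n$ have $n_1>Y^{20}$. Summed over $\alpha\le Y$, these terms contribute $O(QX^{1+\varepsilon}Y^{-2})$.

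Now fix $n_1\le Y^{20}$ and $\nu\ne0$. By (\ref{eq:decay}) we may assume $|\nu|\le Q'X^\varepsilon$ and $n_2\ge X^{1-\varepsilon}/Q'$. The remaining sum has the form
\begin{equation}\label{eq:inner}
\sum_{n_2}\frac{\mu^2(n_2)\lambda(n_2)g(n_2)}{n_2}\,\widehat F_{n_1n_2}\Big(\frac\nu{Q'n_2}\Big),
\end{equation}
where $|g|\le1$, and $g$ has period $Q''=4|\nu|Q'$ and is supported on the units modulo $Q''$. Expand $g$ in Dirichlet characters $\chi$ modulo $Q''$. The series $\sum\mu^2(n)\lambda(n)\chi(n)n^{-s}$ is an entire twisted $L$-function of $E$ times an Euler product that converges absolutely for $\operatorname{Re}s>1/2$. Perron's formula and the convexity bound give
$$\sum_{n\le y}\mu^2(n)\lambda(n)g(n)\ll (Q'')^{O(1)}y^{3/4}.$$
By partial summation, (\ref{eq:inner}) is $\ll(Q'')^{O(1)}X^{3/4+\varepsilon}$. The total over $\alpha$, $n_1$ and $\nu$ is $\ll(QY)^{O(1)}X^{3/4+\varepsilon}$.

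\emph{Step 4: the frequency $\nu=0$.} This term of (\ref{eq:poisson}) is $\widehat F_n(0)$ times the mean value of $\varrho_\alpha(d)\chi_d(n)$. The mean vanishes unless $n_2=1$, and its absolute value is at most $\alpha^{-2}$. By (\ref{eq:full}), we may extend the sum to all $\alpha$ with an error $O(X^{1+\varepsilon}/Y)$. Summing over $\alpha$ and $n$ then gives
$$\frac{\mathfrak dX}{\pi i}\int_{(1)}K(s)\,\mathcal M(s,\varrho)\frac{ds}{s^2}.$$
Move the contour to $\operatorname{Re}s=-1/8$. The residue at $0$ is the main term of (\ref{eq:first}), and the new integral is $O(X^{7/8+\varepsilon})$. Taking $Y$ to be a sufficiently small power of $X$ completes the proof.
\end{proof}

\subsection{The typical size of the derivative}
Put $Z=X^{1/(\log\log X)^2}$. Consider the following data:
\begin{itemize}
\item a square-free positive integer $k\le Z$ prime to $M$;
\item a divisor $m$ of $k$, and signs $\epsilon_q$ for $q\mid m$;
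\item a set $\Pi$ of primes $q\le Z$ not dividing $kM$.
\end{itemize}
Let $\mathcal A$ be the set of $d\in\D\cap[X,2X]$ that have no prime factor in $\Pi$ and satisfy
\begin{equation}\label{eq:class}
k\mid d,\qquad\Big(\frac{d/q}{q}\Big)=\epsilon_q\quad\text{for all }q\mid m .
\end{equation}
The probability of these conditions in $\widehat\D$ is
$$V=2^{-\omega(m)}\prod_{q\mid k}\frac1{q+1}\prod_{q\in\Pi}\frac q{q+1},$$
where $\omega(m)$ is the number of prime factors of $m$.

\begin{prop}\label{prop:typical}
Fix $0<\varepsilon<1$. Uniformly in the above data, we have
$$L'(E^d,1)\le(\log X)^{1/2+2\varepsilon}$$
for all but $O\big(XV(\log X)^{-\varepsilon^2/2}\big)$ elements $d\in\mathcal A$.
\end{prop}

\begin{proof}
Let $J=2\lfloor(\log\log X)^{3/2}\rfloor$ and $e_J(t)=\sum_{j\le J}t^j/j!$. We have
\begin{equation}\label{eq:trunc}
|e_J(t)-\exp(t)|\le2^{-J}\exp(2|t|).
\end{equation}
Let $I(d)$ be the indicator function of (\ref{eq:class}), and let $\omega_\Pi(d)$ be the number of prime factors of $d$ in $\Pi$. Put
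$$S(d)=\sum_{q\le Z,\ q\nmid M}\frac{\lambda(q)\chi_d(q)}{\sqrt q},\qquad
\mathcal B(d)=\sum_{j\le J}(-1)^j\binom{\omega_\Pi(d)}j .$$
The function $\mathcal B$ is Brun's sieve weight. It equals $1$ if $\omega_\Pi=0$. Otherwise it equals $\binom{\omega_\Pi-1}J$, which lies between $0$ and $2^{-J}3^{\omega_\Pi}$. For $|\theta|\le1$, define
$$\varrho_\theta=I\cdot\mathcal B\cdot e_J(\theta S/2)^2\ge0,\qquad
\varrho^*_\theta=I\cdot\mathbf 1_{\omega_\Pi=0}\cdot\exp(\theta S).$$

On expansion, $\varrho_\theta$ becomes a linear combination of functions bounded by $1$, each with a period at most $Z^{3J+2}=X^{o(1)}$ composed of primes $q\le Z$. The absolute values of the coefficients sum to at most $X^{o(1)}$. So Lemma \ref{lem:moment} applies to $\varrho_\theta$, and its error terms are negligible because $V\ge X^{-o(1)}$.

Let $|s|=1/\log X$, and take $\mathcal P=\{q\le Z\}$ in (\ref{eq:model}). For $q\le Z$ we have $q^{-s}=1+O(\log q/\log X)$. Hence (\ref{eq:RS}) gives $\sum_{q\le Z}\lambda(q^2)q^{-1-2s}=O(1)$. Comparison with $L(1+2s,\mathrm{Sym}^2E)$ shows that the continued product over $q>Z$ in (\ref{eq:model}) is $O(1)$. Write $L_{\le Z}=\prod_{q\le Z}L_q(s)$ for the remaining product.

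By (\ref{eq:trunc}) we have
$$|\varrho_\theta-\varrho_\theta^*|\ll I\cdot2^{-J}3^{\omega_\Pi}\exp(2|S|).$$
Conditionally on $I=1$, the means of $9^{\omega_\Pi}\exp(\pm4S)$ and of $|L_{\le Z}|^2$ are products over $q\le Z$ of factors $1+O(1/q)$. By the Cauchy--Schwarz inequality, replacing $\varrho_\theta$ by $\varrho^*_\theta$ changes $\EE[\varrho_\theta]$ and $\EE[\varrho_\theta L_{\le Z}]$ by at most $2^{-J}V(\log X)^{O(1)}$. This is also negligible.

The means involving $\varrho^*_\theta$ factor over primes. Expanding each local factor to second order in $q^{-1/2}$ gives
\begin{align*}
\EE[\varrho^*_\varepsilon]&=V\prod_{q\le Z,\ q\nmid kM}\Big(1+\frac{\varepsilon^2\lambda(q)^2}{2q}+O(q^{-3/2})\Big),\\
\EE[\varrho^*_{-1}L_{\le Z}]&\ll V\prod_{q\le Z,\ q\nmid kM}\Big|1+\frac{\lambda(q)^2/2-1}{q}+O\Big(q^{-3/2}+\frac{\log q}{q\log X}\Big)\Big| .
\end{align*}
Omitting the primes dividing $k$ affects the second product by at most a power of $\log\log X$. By (\ref{eq:RS}), Lemma \ref{lem:moment} and the non-negativity of all terms, we conclude that
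\begin{equation}\label{eq:two}
\sum_{d\in\mathcal A}\varrho_\varepsilon(d)\ll XV(\log X)^{\varepsilon^2/2},\qquad
\sum_{d\in\mathcal A}\varrho_{-1}(d)L'(E^d,1)\ll XV(\log X)^{1/2+o(1)} .
\end{equation}

Let $d\in\mathcal A$. If $S(d)>\varepsilon\log\log X$, then $\varrho_\varepsilon(d)\gg(\log X)^{\varepsilon^2}$, by (\ref{eq:trunc}) and the monotonicity of $e_J$ on $[0,\infty)$. The first bound in (\ref{eq:two}) shows that there are $O(XV(\log X)^{-\varepsilon^2/2})$ such $d$.

If $S(d)\le\varepsilon\log\log X$, then $\varrho_{-1}(d)\gg(\log X)^{-\varepsilon}$. This is clear for $S(d)\le0$ and follows from (\ref{eq:trunc}) otherwise. By the second bound in (\ref{eq:two}), at most $XV(\log X)^{-\varepsilon+o(1)}$ of these $d$ have $L'(E^d,1)>(\log X)^{1/2+2\varepsilon}$.
\end{proof}

\section{Selmer groups in the cyclic cubic case}\label{sec:selmer}

We keep the notation of \S\ref{subsec:family} and assume that $\Q(E[2])$ is cubic. Every prime $q\nmid M$ is then \textbf{split} or \textbf{inert} in this field, and $\#E(\F_q)[2]$ is $4$ or $1$, respectively. The \textbf{split part} of $d\in\D$ is the product of its split prime factors.

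\begin{prop}\label{prop:selmer}
There is a square-free product $m_0$ of split primes with the following property. For every square-free product $m$ of split primes divisible by $m_0$, there are signs $\epsilon_q(m)$, for $q\mid m$, such that
$$\dim_{\F_2}\Sel_2(E^d/\Q)\le1$$
whenever $d\in\D$ has split part $m$ and $\big(\frac{d/q}q\big)=\epsilon_q(m)$ for all $q\mid m$.
\end{prop}

\subsection{Local conditions}
Identify $E^d[2]$ with $E[2]$, and let $W_v(d)\subseteq H^1(\Q_v,E[2])$ be the Kummer image of $E^d(\Q_v)$. Each $H^1(\Q_v,E[2])$ carries a quadratic form whose bilinear form is the Tate pairing. These forms sum to zero on global classes, and every $W_v(d)$ is Lagrangian for them. See \cite[\S4]{PoR} and \cite[\S\S3 and 5]{KMR}.

Let $d\in\D$. Then $W_v(d)=W_v(1)$ unless $v$ divides the split part of $d$. Indeed, $d$ is a square in $\Q_v$ for $v\mid M\infty$. For $v\nmid Md\infty$, both groups are the unramified subgroup. At an inert prime, the whole cohomology group is zero.

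Now let $q$ be split. Then $H^1(\Q_q,E[2])=\mathrm{Hom}(G_{\Q_q},E[2])$ has dimension four. Let $U_q=W_q(1)$ be its unramified subspace, and let $\partial:E[2]\to U_q$ be the Kummer map of $E$ on $2$-torsion points. If $q\mid d$, then $E^d(\Q_q)[2^\infty]=E[2]$. Computing the Kummer cocycle gives
$$W_q(d)=\{\partial(P)+\chi_d\otimes P:\ P\in E[2]\},$$
where $\chi_d$ is viewed as an $\F_2$-valued character of $G_{\Q_q}$. This subspace depends only on the sign $\big(\frac{d/q}q\big)$, and we denote its two values by $W_q^\pm$. Restriction to inertia recovers $P$, so $U_q$, $W_q^+$ and $W_q^-$ are pairwise transverse.

A split quadratic space of dimension four over $\F_2$ has six Lagrangians, which form two families of three. Distinct members of one family are transverse, and members of different families meet in a line. Thus $\{U_q,W_q^+,W_q^-\}$ is one of the families.

\subsection{Proof of Proposition \ref{prop:selmer}}
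Consider a Selmer group $S$ obtained from $\Sel_2(E/\Q)$ by imposing one of the conditions $W^\pm$ at finitely many split primes. Let $q$ be a further split prime, and let $S^\pm$ be the group obtained by replacing $U_q$ with $W_q^\pm$.

Relax the condition at $q$, and let $S_0$ and $\Lambda$ be the kernel and the image of localization at $q$ on the relaxed group. By Poitou--Tate duality and the reciprocity law for the quadratic forms, $\Lambda$ is Lagrangian. Moreover
$$\dim S=\dim S_0+\dim(\Lambda\cap U_q),\qquad\dim S^\pm=\dim S_0+\dim(\Lambda\cap W_q^\pm).$$
There are three possibilities.
\begin{enumerate}
\item If $\Lambda=U_q$, then $\dim S^\pm=\dim S-2$.
\item If $\Lambda$ is one of $W_q^\pm$, then the opposite sign preserves the dimension.
\item If $\Lambda$ belongs to the other family, then both signs preserve the dimension.
\end{enumerate}
So at every $q$ there is a sign for which the dimension does not increase.

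We claim that if $\dim S\ge2$, then (1) occurs for infinitely many $q$. Let $c_1,c_2\in S$ be linearly independent. Restriction to $\Q(E[2])$ is injective, because the degree is odd. The pair $(c_1,c_2)$ restricts to an equivariant homomorphism $G_{\Q(E[2])}\to E[2]^2$. The cubic Galois group acts on $E[2]\simeq\F_4$ through $\F_4^\times$, so the image is an $\F_4$-subspace of $\F_4^2$.

Since $c_1$, $c_2$ and $c_1+c_2$ are non-zero, this subspace lies in none of the three lines defined over $\F_2$. It therefore contains a vector whose two coordinates are linearly independent over $\F_2$. By the Chebotarev density theorem, $S\to U_q$ is surjective for infinitely many split $q$. For these primes $\Lambda=U_q$, which proves the claim.

Applying the claim repeatedly, we find $m_0$ and signs at its prime factors for which the dimension is at most one. We then add the remaining prime factors of $m$ one at a time, always choosing a sign that does not increase the dimension. For $d$ as in the statement, the resulting group is $\Sel_2(E^d/\Q)$. \qed

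\section{Towards Schneider's conjecture}\label{sec:main}

We prove the following statement, which allows arbitrary reduction, several heights at once, and congruence conditions.

\begin{thm}\label{thm:main}
Let $E/\Q$ have root number $-1$, and let $M_0\ge1$. Let $\mathcal H$ be a finite set of pairs $(p,c)$ with $p$ prime and $c\in\Q_p$. For large $X$ there are $\gg X/(\log X)^{2/5}$ square-free integers $d\in[X,2X]$ with $d\equiv1\bmod M_0$ such that
\begin{enumerate}
\item $E^d$ has analytic and Mordell--Weil rank one, and
\item $h_{p,c}(P)\ne0$ for all $(p,c)\in\mathcal H$ and all non-torsion $P\in E^d(\Q)$.
\end{enumerate}
The implied constant depends on $E$, $M_0$ and $\mathcal H$.
\end{thm}

Choose $M$ as in \S\ref{subsec:family}, divisible by $M_0$. By Theorem \ref{thm:count}, it is enough to find $T\ge1$ and a set $\mathcal G\subseteq\D\cap[X,2X]$ such that every $d\in\mathcal G$ satisfies (1) and
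\begin{equation}\label{eq:goal}
\hat h(P_d)\ll T\quad(d\in\mathcal G),\qquad T^2=o(\#\mathcal G),\qquad\#\mathcal G\gg X/(\log X)^{2/5}.
\end{equation}

\subsection{The non-cubic case}
The constant $\kappa$ in (\ref{eq:kappa}) is the mean of $\log\#E[2]^g$ over $g\in\mathrm{Gal}(\Q(E[2])/\Q)$. In the present case $\kappa\ge\frac56\log2>0.57$. By the Chebotarev density theorem and the Tur\'an--Kubilius inequality, $\mathrm{Tam}(d)\ge(\log X)^{0.57}$ for all but $o(X)$ elements of $\D\cap[X,2X]$.

Discard these exceptions and those of Theorem \ref{thm:smith}. Also discard the exceptions of Proposition \ref{prop:typical} for $k=1$, $\Pi=\emptyset$ and $\varepsilon=1/100$. The remaining set $\mathcal G$ has $\gg X$ elements. By Corollary \ref{cor:generator}, it satisfies (\ref{eq:goal}) with $T=X^{1/2}(\log X)^{-1/20}$.

\subsection{The cubic case}
Let $\psi$ be a cubic Dirichlet character cutting out $\Q(E[2])$, and let $m_0$ be as in Proposition \ref{prop:selmer}. Put
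$$Z=X^{1/(\log\log X)^2},\qquad j=\lfloor\tfrac12\log\log X\rfloor .$$
We construct twists $d=mnr$, where $m$ is the split part, $n$ is a product of small inert primes, and $r$ is a large inert prime that adjusts the signs.

\subsubsection{Step 1: the split part}
Let $m$ run over the products of $m_0$ with $j$ further distinct split primes, each at most $Z^{1/(3j)}$. The reciprocals of the available primes sum to $(\frac13+o(1))\log\log X$. Any $j$ of them contribute at most $1+\log j$ to this sum. By Stirling's formula,
\begin{equation}\label{eq:m}
\sum_m\frac1m\ \ge\ \frac{\big((\frac13+o(1))\log\log X\big)^j}{j!}=(\log X)^{\frac12(1+\log\frac23)+o(1)} .
\end{equation}

We retain only those $m$ for which
\begin{equation}\label{eq:BV}
\Big|\pi(y;Mm,a)-\frac{\mathrm{li}(y)}{\phi(Mm)}\Big|\le\frac y{\phi(m)(\log X)^2}
\end{equation}
for all $y\in[X/Z,2X]$ and all $a$ prime to $Mm$. Apply the Bombieri--Vinogradov theorem on each dyadic range of $y$. It shows that the discarded $m$ satisfy $\sum1/\phi(m)\ll(\log X)^{-10}$. Hence (\ref{eq:m}) remains valid.

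\subsubsection{Step 2: the inert part}
Let $n$ run over the square-free products of inert primes with $n\le Z^{1/2}$ and $\psi(n)\ne1$. We claim that
\begin{equation}\label{eq:n}
\sum_n\frac1n\gg(\log Z)^{2/3}=(\log X)^{2/3+o(1)} .
\end{equation}
The reciprocals of all square-free integers up to $y$ sum to $\gg\log y$. The product of $1+1/q$ over the primes $q\le y$ that are split or divide $M$ is $O((\log y)^{1/3})$. This proves the bound without the condition on $\psi$.

The same argument works if one fixed inert prime $q_0$ is excluded. For $n$ prime to $q_0$, at least one of $\psi(n)$ and $\psi(q_0n)$ differs from $1$. This gives (\ref{eq:n}).

\subsubsection{Step 3: the large prime}
Fix $m$ and $n$, and put $k=mn$. Then $k\le Z$ for large $X$. Let $\mathcal G_k$ be the set of integers $d=kr\in[X,2X]$, with $r$ prime, such that
$$d\equiv1\bmod M,\qquad\Big(\frac{d/q}q\Big)=\epsilon_q(m)\quad\text{for all }q\mid m .$$
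These conditions place $r$ in a union of $\phi(m)2^{-\omega(m)}$ reduced classes modulo $Mm$. Since $\omega(m)=j+O(1)$, the estimate (\ref{eq:BV}) gives
\begin{equation}\label{eq:r}
\#\mathcal G_k\gg\frac X{2^jk\log X}.
\end{equation}

Since $r>Z$, the sets $\mathcal G_k$ are disjoint subsets of $\D$. The congruence $d\equiv1\bmod M$ forces $\psi(r)=\psi(n)^{-1}\ne1$. So $r$ is inert, and $d$ has split part $m$. By Proposition \ref{prop:selmer} and Corollary \ref{cor:generator}, every $d\in\mathcal G_k$ satisfies (1). Also
\begin{equation}\label{eq:tam}
\mathrm{Tam}(d)\ge4^j\gg(\log X)^{\log2}.
\end{equation}

\subsubsection{Step 4: comparison of the exponents}
Let $\Pi$ consist of all primes $q\le Z$ not dividing $kM$. The corresponding set $\mathcal A$ of Proposition \ref{prop:typical} contains $\mathcal G_k$, and
$$V=\frac1{2^{\omega(m)}k}\prod_{q\le Z,\ q\nmid M}\frac q{q+1}\ll\frac{(\log\log X)^2}{2^jk\log X}.$$
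Take $\varepsilon=1/2000$. By (\ref{eq:r}), the number of exceptions in that proposition is $o(\#\mathcal G_k)$, uniformly in $k$. Remove them, and let $\mathcal G$ be the union of the remaining sets. Combining (\ref{eq:m}), (\ref{eq:n}) and (\ref{eq:r}), we obtain
$$\#\mathcal G\ \ge\ X(\log X)^{-\frac13-\frac12(\log3-1)+o(1)},\qquad\tfrac13+\tfrac12(\log3-1)=0.3826\ldots$$

By (\ref{eq:tam}) and Corollary \ref{cor:generator}, we have $\hat h(P_d)\ll T$ on $\mathcal G$, where $T=X^{1/2}(\log X)^{1/2+2\varepsilon-\log2}$. Now
$$T^2=X(\log X)^{-(2\log2-1-4\varepsilon)},\qquad2\log2-1-4\varepsilon=0.3842\ldots$$
Thus (\ref{eq:goal}) holds, and Theorem \ref{thm:main} is proved. \qed

\subsection{Proof of Theorem \ref{thm:simple}}
If $E$ has root number $-1$, put $d_0=1$. Otherwise choose a negative square-free $d_0\equiv1\bmod 8Np$. In both cases $E^{d_0}$ has root number $-1$ and good ordinary reduction at $p$. Apply Theorem \ref{thm:main} to $E^{d_0}$, with $M_0=p|d_0|$ and the canonical value of $c$ from Proposition \ref{prop:height}. The resulting integers $d_0d$ are square-free and prime to $p$. In rank one, non-degeneracy is the non-vanishing of the height of a generator. Rescaling $X$ gives the theorem. \qed

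\section{Applications to the $p$-adic Birch and Swinnerton-Dyer conjecture}\label{sec:app}

\begin{thm}[Perrin-Riou, Schneider]\label{thm:PR}
Let $E'/\Q$ be an elliptic curve of analytic rank one, and let $p$ be an odd prime of good ordinary reduction. Suppose that the canonical $p$-adic height of a generator is non-zero. Then
\begin{enumerate}
\item $\ord_{s=1}L_p(E',s)=1$, and
\item the dual $p^\infty$-Selmer group of $E'$ over the cyclotomic $\Z_p$-extension is a torsion Iwasawa module whose characteristic series has a simple zero at the trivial character.
\end{enumerate}
\end{thm}
\begin{proof}
Part (1) is a consequence of the $p$-adic Gross--Zagier formula \cite{PR}. Part (2) is Schneider's theorem \cite{Sch2}, which applies because the Tate--Shafarevich group is finite by Gross--Zagier and Kolyvagin.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:simple}]
The twists in Theorem \ref{thm:simple} have good ordinary reduction at $p$, since $p\nmid d$. Theorem \ref{thm:PR} applies to each of them.
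\end{proof}

\end{document}
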